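\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bs}{\boldsymbol}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\p}{\partial}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}

\title{Uniqueness of bubbling wave maps with prescribed radiation}
\author{Claude}
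\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider one-equivariant wave maps into the two-sphere that blow up in finite time by concentrating one harmonic map. Jendrej, Lawrie and Rodriguez constructed such solutions for radiation vanishing like $r^\nu$ with $\nu>9/2$, found their rate, and conjectured that the radiation determines the solution. We prove this conjecture. Moreover, we obtain existence, the sharp rate and uniqueness for every $\nu>0$, which is the whole finite energy range, and for regularly varying radiation. It follows that these singularities have exactly one energy conserving continuation.
\end{abstract}

\maketitle

\section{Introduction}

A wave map $\R^{1+2}\to\mathbb S^2$ is $1$-equivariant if, in polar coordinates $(r,\vartheta)$, it has the form $(\sin u\cos\vartheta,\sin u\sin\vartheta,\cos u)$ with $u=u(t,r)$. The angle $u$ then solves
\begin{equation}\label{eq:wm}
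\p_t^2u-\p_r^2u-\frac1r\p_ru+\frac{\sin2u}{2r^2}=0 .
\end{equation}
We write $\bs u=(u,\p_tu)$. The flow conserves the scale invariant energy
\[
\E(\bs u)=\pi\int_0^\infty\Big((\p_tu)^2+(\p_ru)^2+\frac{\sin^2u}{r^2}\Big)r\ud r .
\]
Distances are measured in $\HH=H\times L^2$, where $L^2=L^2(r\ud r)$ and $\|v\|_H^2=\|\p_rv\|_{L^2}^2+\|v/r\|_{L^2}^2$. The harmonic maps $Q_\lam(r)=2\arctan(r/\lam)$ give stationary solutions $\bs Q_\lam=(Q_\lam,0)$ of energy $4\pi$. We set $Q=Q_1$ and $\bs\pi=(\pi,0)$, and we let $\HH_1=\bs Q+\HH$ be the class of maps of degree one.

\subsection{Main results}
Finite time blow-up for \eqref{eq:wm} was established by Krieger, Schlag, Tataru \cite{KST} and by Rapha\"el, Rodnianski \cite{RR}; see Rodnianski, Sterbenz \cite{RS} for higher equivariance classes. Its qualitative form is given by the soliton resolution theorem of Duyckaerts, Kenig, Martel, Merle \cite{DKMM} and Jendrej, Lawrie \cite{JL}. If a finite energy solution on $(0,T]$ does not extend to $t=0$, then, up to an additive multiple of $\bs\pi$,
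\begin{equation}\label{eq:sr}
\bs u(t)=\sum_{j=1}^n\iota_j(\bs Q_{\lam_j(t)}-\bs\pi)+\bs u_0^*+o_\HH(1),\qquad \E(\bs u)=n\E(\bs Q)+\E(\bs u_0^*),
\end{equation}
where $n\ge1$, $\iota_j=\pm1$ and $\lam_1\ll\dots\ll\lam_n\ll t$ as $t\to0^+$. The map $\bs u_0^*$ is the \emph{radiation}. We denote by $\bs u^*(t)$ the solution of \eqref{eq:wm} with $\bs u^*(0)=\bs u_0^*$.

By a \emph{one-bubble solution with radiation} $\bs u_0^*\in\HH$ we mean a solution $\bs u\in C((0,T];\HH_1)$ such that
\begin{equation}\label{eq:one}
\bs u(t)=\bs Q_{\bar\lam(t)}+\bs u_0^*+o_\HH(1),\qquad \bar\lam(t)=o(t),\qquad t\to0^+ .
\end{equation}
Jendrej, Lawrie and Rodriguez \cite{JLR} studied radiation behaving like $(qr^\nu,0)$ or $(0,qr^{\nu-1})$ at the origin, with $\nu>9/2$. They showed that a one-bubble solution exists exactly when $q<0$, and that all such solutions concentrate at the same rate, an explicit multiple of $t^{\nu+1}/|\log t|$. Their \emph{Radiative Uniqueness Conjecture} \cite[Section 1.2]{JLR} asserts that there is only one such solution. We prove it for the following larger class of radiation.

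\begin{definition}\label{d:adm}
Let $\nu>0$, and let $\theta$ be a positive $C^1$ function with $r\theta'(r)/\theta(r)\to\nu$ as $r\to0$. A pair $\bs u_0^*=(u_0^*,u_1^*)\in\HH$ is \emph{admissible} if, for small $r>0$, it is smooth and
\begin{gather*}
u_0^*(r)=(q_0+o(1))\theta(r),\qquad ru_1^*(r)=(q_1+o(1))\theta(r),\\
|(r\p_r)^ku_0^*(r)|+r|(r\p_r)^ku_1^*(r)|\le C_k\theta(r)\quad\text{for all }k\ge0,
\end{gather*}
where $\sigma:=p_0q_0+p_1q_1\ne0$ and
\[
p_0=\frac{\nu(\nu+2)}2\int_0^1\frac{x^{\nu+2}\ud x}{\sqrt{1-x^2}},\qquad
p_1=\frac{\nu+1}2\int_0^1\frac{x^{\nu+1}\ud x}{\sqrt{1-x^2}} .
\]
\end{definition}

\begin{theorem}[Main Theorem]\label{t:main}
Let $\nu>0$ and let $\bs u_0^*$ be admissible.
\begin{itemize}
\item[\textbf{(a)}] \textbf{Construction:} If $\sigma<0$, there is a one-bubble solution $\bs u_c$ with radiation $\bs u_0^*$. It satisfies
\begin{gather}
\|\bs u_c(t)-\bs Q_{\lam(t)}-\bs u^*(t)\|_\HH\lesssim\theta(t)|\log t|^{-1/2},\label{eq:err}\\
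\lam(t)=\Big(\frac{|\sigma|}{\nu^2(\nu+1)}+o(1)\Big)\frac{t\,\theta(t)}{|\log t|},\label{eq:rate}
\end{gather}
for a scale $\lam$ which obeys the more precise law
\begin{equation}\label{eq:law}
\lam(t)\log\frac t{\lam(t)}=-\int_0^t(t-s)\,\p_ru^*(s,0)\ud s+O(\lam(t)).
\end{equation}
\item[\textbf{(b)}] \textbf{Classification:} If $\bs u$ is any solution satisfying \eqref{eq:one}, then $\sigma<0$ and $\bar\lam(t)/\lam(t)\to1$.
\item[\textbf{(c)}] \textbf{Uniqueness:} Any solution satisfying \eqref{eq:one} equals $\bs u_c$ on their common interval of existence.
\end{itemize}
\end{theorem}

The conjecture was motivated by the problem of continuing a solution through its singularity.

\begin{corollary}[Unique continuation]\label{c:cont}
Let $\bs u_0^*$ be admissible, with $\sigma$ of either sign. For small $t>0$ there is exactly one solution of \eqref{eq:wm} that has energy $\E(\bs Q)+\E(\bs u_0^*)$ and converges to $\bs u_0^*$ in $\HH(r\ge\delta)$ for every $\delta>0$ as $t\to0^+$. It has one bubble, of sign $-\operatorname{sgn}\sigma$.
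\end{corollary}

Thus a solution that loses one bubble as $t\to0^-$ and leaves admissible radiation can be continued to small $t>0$, with the same energy, in exactly one way.

\begin{remark}[Range of rates]
A pure power $r^\nu$ has finite energy near $r=0$ only if $\nu>0$, so the range of powers is optimal. The choice $\theta=r^\nu|\log r|^\gamma$ gives $\lam\sim c\,t^{\nu+1}|\log t|^{\gamma-1}$ for all $\nu>0$ and $\gamma\in\R$. These rates were derived formally in \cite{JLR} for $\nu>9/2$. For $\gamma=1$ they are, to leading order, the rates of \cite{KST}, in the full range obtained by Gao, Krieger \cite{GK}.
\end{remark}

\begin{remark}[Hypotheses]
The one-bubble hypothesis is the one made in \cite{JLR}, and we do not treat several bubbles or the case $\sigma=0$. The statement in \cite{JLR} allows remainders $o(r^\nu)$, while the proofs there are written for cut-off pure powers. Definition~\ref{d:adm} contains these profiles, and it allows all remainders that satisfy the derivative bounds. We make no claim about rougher remainders.
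\end{remark}

\subsection{Discussion of Theorem~\ref{t:main}}

\subsubsection{Relationship with previous work}
Since \cite{JLR}, Kim \cite{Kim} has found the sharp constant in the stable regime of \cite{RR}, Jeong \cite{Jeong} has constructed smooth solutions with quantized rates, and Pillai \cite{P1,P2} has constructed large families of global non-scattering solutions. For $k$-equivariant maps with $k\ge2$, Jendrej, Yin, Zhao \cite{JYZ} proved that smooth radiation is incompatible with blow-up. Kim, Kwon, Oh \cite{KKO} constructed blow-up solutions of the self-dual Chern--Simons--Schr\"odinger equation with prescribed radiation, in an optimal range of exponents. The closest uniqueness theorem for wave maps is that of Jendrej, Lawrie \cite{JL2} on pure two-bubble solutions in high equivariance classes. Like the theorem of Rapha\"el, Szeftel \cite{RaSz} on minimal mass blow-up, it concerns solutions without radiation.

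\subsubsection{Origin of the methods}
The plan of first constructing a precise solution and then comparing all others with it is that of \cite{RaSz,JL2}. Backward constructions go back to Merle \cite{Merle} and Martel \cite{Martel}. The factorization of the linearized operator is central in \cite{RS,RR}, and the nonlinear variable $\p_ru-\sin u/r$ was used for \eqref{eq:wm} by Bejenaru, Krieger, Tataru \cite{BKT}. Matching the bubble to a wave that it emits, which leads to an integro-differential equation for the scale, follows Pillai \cite{P1,P2}; see also \cite{Kim}. The functions $\zeta,b$ and the sign argument in Section~\ref{s:class} are adapted from \cite{JLR}. The main new ingredient is the difference estimate of Proposition~\ref{p:diff}.

\subsection{Outline of the proof}
In the variables $X=(\p_tu,\p_ru-\sin u/r)$, equation \eqref{eq:wm} is a skew-symmetric first order system. At $u=Q$ its generator has no eigenvalues, because the scaling mode is not square integrable. By the RAGE theorem, every compact error term is therefore small on time average, including the velocity of the scale. This is proved in Section~\ref{s:mod}, and it takes the place of the virial correction in \cite{JLR}.

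In Section~\ref{s:diff} we introduce a distance between solutions that agree outside the light cone. We show that it grows more slowly than $t^{\nu/2}$, provided the two scales are comparable and one of the solutions is sufficiently regular near its bubble. In Section~\ref{s:constr} we build an approximate solution, and the difference estimate turns it into an exact solution with this regularity. In Section~\ref{s:class} we show that any one-bubble solution has the same scale to leading order. Its distance to $\bs u_c$ is then $O(\theta(t))$, and the growth bound forces it to vanish.

\section{Preliminaries}

\subsection{Notation}
We write $\|\cdot\|$ and $\ang{\cdot,\cdot}$ for the norm and inner product of $L^2$ and of $L^2\times L^2$, and $\ang y=(1+y^2)^{1/2}$. We often use $\|v\|_{L^\infty(r\le\rho)}\lesssim\|v\|_{H(r\le\rho)}$. Fix a smooth cutoff $\chi$ with $\chi=1$ on $[0,1/4]$ and $\chi=0$ on $[1/2,\infty)$, and let $\chi_R=\chi(\cdot/R)$. Put $D=t\p_t$, $\Delta=\p_r^2+r^{-1}\p_r$ and
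\[
f(u)=\tfrac12\sin2u,\qquad\Box=\p_t^2-\Delta+r^{-2},\qquad\PP(u)=\p_t^2u-\Delta u+r^{-2}f(u).
\]
Equations hold in the sense of distributions in $r>0$. Constants may depend on $\bs u_0^*$.

\subsection{The harmonic map}
We have $\Lambda Q:=y\p_yQ=\sin Q=2y/(1+y^2)$, $1+\cos Q=2/(1+y^2)$ and $\int_0^\infty(\Lambda Q)^3\ud y=2$. Let $\Lambda Q_\lam=\sin Q_\lam$ and
\[
\Gamma_\lam=-\p_\lam Q_\lam=\frac{2r}{r^2+\lam^2},\qquad A_\lam=\p_r-\frac{\cos Q_\lam}r,\qquad\LL_\lam=A_\lam^*A_\lam=-\Delta+\frac{\cos2Q_\lam}{r^2}.
\]
Then $A_\lam\Gamma_\lam=0$, and for $R\ge\lam$ and $k=1,2$,
\begin{equation}\label{eq:Gamma}
\ang{\Gamma_\lam,\chi_R\Gamma_\lam}=4\log\frac R\lam+O(1),\qquad\|\p_\lam^k\Gamma_\lam\|\lesssim\lam^{-k},\qquad\|\p_\lam\Gamma_\lam\|_{L^1(r\ud r)}\lesssim1 .
\end{equation}

\subsection{The Cauchy problem}
We use the standard theory \cite{STZ,ShSt}. Equation \eqref{eq:wm} is locally well-posed at finite energy and has finite speed of propagation, and a solution continues as long as its energy does not concentrate at $r=0$. In particular (see \cite[Section 6]{JLR}), \eqref{eq:one} implies
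\begin{equation}\label{eq:ext}
\bs u(t,r)=\bs\pi+\bs u^*(t,r)\qquad\text{for }r\ge t .
\end{equation}
Let $\|w\|_{\mathcal S}=\|\bs w\|_{L^\infty_t\HH}+\|r^{-1/2}w\|_{L^2_tL^\infty_r}$. The following weighted Strichartz estimate follows from the classical argument for maximal multipliers \cite{RdF}.

\begin{lemma}\label{l:str}
We have $\|w\|_{\mathcal S}\lesssim\|\bs w(t_0)\|_\HH+\|\Box w\|_{L^1_tL^2}$.
\end{lemma}

\begin{proof}
By Duhamel's formula we may assume $\Box w=0$. The Hankel transform gives
\[
r^{-1/2}w(t,r)=\int_\R m(r\xi)e^{it\xi}a(\xi)\ud\xi,\qquad m(\xi)=|\xi|^{-1/2}J_1(|\xi|),
\]
with $\|a\|_{L^2(\R)}\simeq\|\bs w(t_0)\|_\HH$. Split $m$ smoothly into pieces $m_j$ supported in $|\xi|\simeq2^j$, and let $w_j$ be the corresponding integrals. Then $\|m_j\|_\infty\|\xi m_j'\|_\infty\lesssim2^{-|j|}$. Since $\sup_r|w_j|^2\le2\int|w_j||r\p_rw_j|\ud r/r$, Cauchy--Schwarz and Plancherel's theorem in $t$ give $\|w_j\|^2_{L^2_tL^\infty_r}\lesssim2^{-|j|}\|a\|_{L^2(\R)}^2$. Now sum over $j$.
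\end{proof}

We have $\|r^{-2}w_1w_2w_3\|_{L^1_tL^2}\le\prod\|w_i\|_{\mathcal S}$ and $\mathcal S\subset L^\infty_{t,r}$. Hence $w\mapsto r^{-2}(w-f(w))$ is analytic from $\mathcal S$ to $L^1_tL^2$ and vanishes to third order. So for small data in $\HH$ and small $\RR\in L^1_tL^2$, the solution of $\PP(w)=\RR$ is global, lies in $\mathcal S$, and depends analytically on the data and on $\RR$.

Solutions of $\PP(u)=\RR$ that vanish at $r=0$ are always understood to lie locally in $\mathcal S$. For finite energy solutions of \eqref{eq:wm} this follows from Lemma~\ref{l:str}, because the local theory places $\Box u$ locally in $L^1_tL^2$.

\begin{lemma}\label{l:pot}
There is $\eta_0>0$ with the following property. Let $\PP(u_1)=0$ and $\PP(u_2)=\RR$ on an interval $I$, with $\int_I\|\RR\|\le\eta_0$, and let $0<\rho\le\inf I$. Suppose that each $\bs u_j(t)$ is within $\eta_0$, in $\HH(r\le t)$, of a harmonic map $\bs Q_\lam$ with $\lam\ge\rho$. Then
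\[
\int_I\Big\|\frac{\cos u_1-\cos u_2}r\Big\|_{L^\infty(r\le t)}\ud t\lesssim\Big(1+\frac{|I|}\rho\Big)\sup_I\|\bs u_1-\bs u_2\|_{\HH(r\le t)}+\int_I\|\RR\|\ud t .
\]
\end{lemma}

\begin{proof}
Fix a small absolute constant $c$. On $r\ge c\rho$ use the $L^\infty$ bound for $u_1-u_2$. For $r\le c\rho$, divide $I$ into $O(1+|I|/\rho)$ intervals of length at most $c\rho$. Since $\|\bs u_j\|_{\HH(r\le4c\rho)}\lesssim c+\eta_0$, on each of them $u_j$ agrees for $r\le c\rho$ with the small solution whose data are cut off by $\chi_{8c\rho}$. Now use $|\cos u_1-\cos u_2|\le|u_1-u_2|(|u_1|+|u_2|)$ and the Lipschitz dependence in $\mathcal S$.
\end{proof}

\subsection{The radiation inside the light cone}

\begin{lemma}\label{l:rad}
Let $\bs u_0^*$ be admissible. For small $t>0$, the function $u^*/r$ is smooth and even in $r$ for $|r|\le t/2$, and
\begin{equation}\label{eq:rad}
\|\bs u^*(t)\|_{\HH(r\le t)}\lesssim\theta(t),\qquad|\p_t^j\p_r^k(u^*/r)|\le C_{jk}\frac{\theta(t)}{t^{1+j+k}}\quad(r\le t/2).
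\end{equation}
The function $F(t):=-\p_ru^*(t,0)$ satisfies $F=-(\sigma+o(1))\theta/t$ and $tF'/F\to\nu-1$.
\end{lemma}

\begin{proof}
For small $\rho$, let $w^\rho$ solve \eqref{eq:wm} with data $\chi_{16}(r)(u_0^*(\rho r),\rho u_1^*(\rho r))$. Then $w^\rho(t,r)=u^*(\rho t,\rho r)$ for $r\le t\le2$. The data of the solutions $w^\rho(e^st,e^sr)$ form a smooth curve in $\HH$. Each of its derivatives is $O(\theta(\rho))$, because $\int_0^{8\rho}\theta^2\ud r/r\lesssim\theta(\rho)^2$. Analytic dependence gives, for all $k\ge0$,
\[
\|(t\p_t+r\p_r)^kw^\rho\|_{\mathcal S}+\|r^{-2}(t\p_t+r\p_r)^k(w^\rho-f(w^\rho))\|_{L^1_tL^2}\le C_k\theta(\rho).
\]
For $y$ in the unit ball of $\R^4$ put $V(s,y)=w^\rho(e^s,e^s|y|)/|y|$. Then
\[
(\delta_{ij}-y_iy_j)\p_{ij}V-4y\cdot\nabla V-2V=\p_s^2V-(2y\cdot\nabla+3)\p_sV-\frac{|y|V-f(|y|V)}{|y|^3}.
\]
The left side is elliptic, and the last term is a smooth function of $(y,V)$ vanishing at $V=0$. Locally in $s$, all $\p_s^kV$ are in $L^\infty_sH^1_y$. All $s$-derivatives of the last term are in $L^1_sL^2_y$, hence also in $L^\infty_sL^2_y$. Interior elliptic estimates now place all $\p_s^kV$ successively in $H^2$, in $W^{2,4}$, in $W^{2,p}$ for $p<\infty$, and in every H\"older class, with norms $O(\theta(\rho))$. This proves \eqref{eq:rad}.

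As $\rho\to0$, the data of $w^\rho/\theta(\rho)$ converge in $\HH$ to $\chi_{16}(q_0r^\nu,q_1r^{\nu-1})$. So $w^\rho/\theta(\rho)$ converges to the solution $w_L$ of $\Box w_L=0$ with these data. By the bounds just proved, $V/\theta(\rho)$ converges locally with all derivatives. Since $w_L/r$ is a free wave on $\R^{1+4}$, Poisson's formula gives, for $0<t\le2$,
\[
\p_rw_L(t,0)=\frac{q_0}2\,\p_t\frac1t\p_t\int_0^t\frac{x^{\nu+2}\ud x}{\sqrt{t^2-x^2}}+\frac{q_1}{2t}\,\p_t\int_0^t\frac{x^{\nu+1}\ud x}{\sqrt{t^2-x^2}}=\sigma t^{\nu-1}.
\]
Evaluating this function and its derivative at $t=1$ proves the claims about $F$.
\end{proof}

From now on $t>0$ is small, and
\[
\eps(t):=t|F(t)|\simeq\theta(t),\qquad L(t):=\log(1/\eps(t))=(\nu+o(1))|\log t| .
\]
Since $D\eps/\eps\to\nu$, we have $\eps(2t)\simeq\eps(t)$ and $\eps(s)\le(s/t)^{3\nu/4}\eps(t)$ for $s\le t$. Also
\begin{equation}\label{eq:kar}
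\int_0^t|F|\ud s=\frac{1+o(1)}\nu\,\eps,\qquad\int_0^t(t-s)|F(s)|\ud s=\frac{1+o(1)}{\nu(\nu+1)}\,t\eps .
\end{equation}
By \eqref{eq:rad}, $|u^*|\lesssim r|F|$ for $r\le t$, and $u^*=-rF+O(|F|r^3/t^2)$ for $r\le t/2$.

\section{Modulation and averaged local decay}\label{s:mod}

\subsection{The first order system}
Define
\[
X[u]=\Big(\p_tu,\ \p_ru-\frac{\sin u}r\Big),\qquad\A_u(\phi,\psi)=\Big(\p_r\psi+\frac{1+\cos u}r\psi,\ \p_r\phi-\frac{\cos u}r\phi\Big),
\]
and $(\phi,\psi)^\perp=(\psi,-\phi)$. Direct computation gives
\begin{equation}\label{eq:sys}
\p_tX[u]=\A_uX[u]+(\PP(u),0),\qquad(\A_{u_1}-\A_{u_2})Y=\frac{\cos u_1-\cos u_2}r\,Y^\perp .
\end{equation}
The Bogomol'nyi identity says that $\pi\|X[u]\|^2$ equals $\E(\bs u)-4\pi$ for $\bs u\in\HH_1$, and $\E(\bs u)$ for $\bs u\in\bs\pi+\HH$.

\subsection{The modulation parameter}
Fix a smooth nonincreasing $G:\R\to[0,1]$, equal to $1$ below $Q(3/4)$ and to $0$ above $Q(5/4)$, with $\int_0^\infty G(Q)\ud y=1$. We define the scale of $u$ at time $t$ by
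\[
\ell=\ell[u](t):=\int_0^tG(u(t,r))\ud r .
\]
Note that $\int G(Q_\lam)\ud r=\lam$, and hence $\int G'(Q_\lam)\Gamma_\lam\ud r=-1$.

Let $\TT_\lam\psi$ be the solution $g$ of $A_\lam g=\psi$ with $\int G'(Q_\lam)g\ud r=0$. It is $\Gamma_\lam(r)\int_\lam^r\psi/\Gamma_\lam$ plus a multiple of $\Gamma_\lam$. In the variable $x=\log(r/\lam)$, this integral acts on $r\psi\in L^2(\mathrm dx)$ with a kernel bounded by $2e^{-|x-x'|}$. So $\TT_\lam$ maps $L^2(r\le\rho)$ to $H(r\le\rho)$ boundedly, uniformly for $2\lam\le\rho\le\infty$. Since $g-\TT_\lam A_\lam g$ is a multiple of $\Gamma_\lam$,
\begin{equation}\label{eq:T}
\|g-\TT_\lam A_\lam g\|_{H(r\le\rho)}\lesssim\frac1\lam\Big|\int G'(Q_\lam)g\ud r\Big| .
\end{equation}

\begin{lemma}[Modulation Lemma]\label{l:mod}
Suppose that $\|\bs u(t)-\bs Q_{\bar\lam(t)}\|_{\HH(r\le t)}+\bar\lam(t)/t\le\eta$ on a time interval, with $\eta$ small. Then $|\ell/\bar\lam-1|\lesssim\eta$. Writing $X[u]=(\phi,\psi)$, we have for $2\ell\le\rho\le t$
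\begin{equation}\label{eq:mod}
\|u-Q_\ell\|_{H(r\le\rho)}\lesssim\|\psi\|_{L^2(r\le\rho)},\qquad\ell'=\int_{\ell/2}^{2\ell}G'(u)\phi\ud r .
\end{equation}
In particular $|\ell'|\lesssim\|\phi\|_{L^2(r\le2\ell)}$.
\end{lemma}

\begin{proof}
The first claim and the formula for $\ell'$ follow from $|u-Q_{\bar\lam}|\lesssim\eta$ and the support of $G'$. For $g=u-Q_\ell$ we have $|g|\lesssim\eta$, $\psi=A_\ell g+O(g^2/r)$ and $\int_0^t(G(Q_\ell+g)-G(Q_\ell))\ud r=0$. Hence \eqref{eq:T} gives $\|g\|_{H(r\le\rho)}\lesssim\|\psi\|_{L^2(r\le\rho)}+\eta\|g\|_{H(r\le\rho)}$.
\end{proof}

\subsection{Averaged local decay}
For a function $g$ and a pair $Y=(\Phi,\Psi)$ put
\[
|g|_\lam^2=\int g^2\frac{\lam\ud r}{r^2+\lam^2},\qquad[Y]_\lam=\Big|\int G'(Q_\lam)\Phi\ud r\Big|+|\TT_\lam\Psi|_\lam\lesssim\|Y\| .
\]
In the variable $\log r$, the space $H$ becomes $H^1(\R)$, and the weight in $|\cdot|_1$ tends to zero at both ends. Therefore $[Y]_1\simeq\|\mathcal CY\|$ for a \emph{compact} operator $\mathcal C$ with values in a Hilbert space.

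\begin{proposition}\label{p:rage}
For every $\delta>0$ there are $\eta,C_\delta>0$ with the following property. Let $u$ solve \eqref{eq:wm} on a compact interval $J$, with $\|\bs u-\bs Q_\ell\|_{\HH(r\le t)}+\ell/t\le\eta$. Let $Y\in C(J;L^2\times L^2)$ vanish for $r\ge t$ and solve $\p_tY=\A_uY+S$, with $S\in L^1(J;L^2\times L^2)$. Then
\begin{equation}\label{eq:enid}
\frac{\mathrm d}{\mathrm dt}\|Y\|^2=2\ang{S,Y}.
\end{equation}
Moreover, for every positive $C^1$ weight $\varrho(t)$ with $\ell|\varrho'|\le\eta\varrho$,
\begin{equation}\label{eq:rage}
\int_J\varrho[Y]_\ell\ud t\le\delta\int_J\varrho\|Y\|\ud t+C_\delta\int_J\varrho\ell\|S\|\ud t+C_\delta\sup_J\varrho\ell\|Y\| .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the operator $\A_Q$.} After conjugation by $r^{1/2}$, $i\A_Q$ is a symmetric Dirac operator on the half-line. The solutions of $\A_QY=0$ are spanned by $(\Lambda Q,0)$ and $(0,1/(r\Lambda Q))$. The second is not square integrable at either endpoint. By Weyl's alternative \cite[Chapter 5]{W}, both endpoints are in the limit point case, so $\A_Q$ is essentially skew-adjoint on $C_c^\infty(0,\infty)^2$. In particular, distributional solutions in $C_tL^2$ with forcing in $L^1_tL^2$ are given by Duhamel's formula.

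Zero is not an eigenvalue, because $\Lambda Q\notin L^2$ either. If $\A_Q(\Phi,\Psi)=i\xi(\Phi,\Psi)$ with real $\xi\ne0$, then $\LL_1\Phi=\xi^2\Phi$. Thus $r^{1/2}\Phi$ solves a Schr\"odinger equation at positive energy, with a potential integrable at infinity. Such an equation has no nonzero square integrable solution. So $\A_Q$ has no eigenvalues.

The RAGE theorem \cite[Theorem 5.8]{CFKS} states that, for a unitary group whose generator has no eigenvalues, the time averages of the conjugates of a compact operator tend to zero in operator norm. We apply it to $\mathcal C^*\mathcal C$. Given $\delta'>0$, it yields $M\ge1$ such that
\begin{equation}\label{eq:M}
\int_0^M[e^{t\A_Q}Y_0]_1\ud t\le\delta'M\|Y_0\|\qquad\text{for all }Y_0 .
\end{equation}

\emph{Step 2: one window.} Let $I=[s,s+M\ell(s)]\cap J$. Since $|\ell'|\lesssim\eta$, both $\ell$ and $\varrho$ vary by a factor $1+O(M\eta)$ on $I$. By \eqref{eq:sys},
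\[
\p_tY=\A_{Q_{\ell(s)}}Y+VY^\perp+S,\qquad V=\mathbf 1_{r\le t}\,\frac{\cos u-\cos Q_{\ell(s)}}r,
\]
and $\int_I\|V\|_{L^\infty}\lesssim M^2\eta$ by Lemma~\ref{l:pot}. Since $\ang{VY^\perp,Y}=0$, we obtain \eqref{eq:enid}.

Dilations are strongly continuous and $\mathcal C$ is compact. So for small $\eta$ we have $[Y]_{\ell(t)}\le[Y]_{\ell(s)}+\delta'\|Y\|$ on $I$. If $|I|=M\ell(s)$, then Duhamel's formula, the rescaled form of \eqref{eq:M}, and \eqref{eq:enid} give
\[
\int_I[Y]_\ell\lesssim|I|\Big((\delta'+M^2\eta)\sup_I\|Y\|+\int_I\|S\|\Big)\lesssim\delta'\int_I\|Y\|+M\int_I\ell\|S\|,
\]
provided $M^2\eta\le\delta'\le1$.

\emph{Step 3: summation.} Divide $J$ into consecutive windows, multiply by $\varrho$ and sum. The last window may be incomplete, and it contributes $O(M\sup_J\varrho\ell\|Y\|)$. Take $\delta'$ to be a small multiple of $\delta$.
\end{proof}

\section{Energy estimate for the difference of two solutions}\label{s:diff}

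In this section $\lam(t)$ is a fixed $C^2$ function such that
\begin{equation}\label{eq:kappa}
\kappa:=\lam/t\simeq\eps/L,\qquad t|\lam'|+t^2|\lam''|\lesssim\lam .
\end{equation}
It will be chosen in Section~\ref{s:constr}. We remove the expected velocity of the bubble from $X[u]$ by setting
\[
Y[u]=X[u]+(\lam'\chi_t\Gamma_{\ell[u]},0).
\]
Let $B\ge1$. We say that $\bs u\in C(J;\HH_1)$ is \emph{$B$-close} if on $J$ it satisfies \eqref{eq:ext} and
\[
\|\bs u-\bs Q_{\ell[u]}\|_{\HH(r\le t)}\le B\eps,\qquad\tfrac12\le\ell[u]/\lam\le2 .
\]
We say that it is \emph{$B$-regular} if, in addition,
\begin{equation}\label{eq:reg}
\|\ang{r/\lam}^{-2}Y[u]\|_{L^2(r\le t)}\le B\kappa^2 .
\end{equation}
The distance between two such maps at time $t$ is
\[
N(u_1,u_2)=\|Y[u_1]-Y[u_2]\|+t^{-1}|\ell[u_1]-\ell[u_2]| .
\]

\begin{proposition}\label{p:diff}
For every $B$ there are $T_B,C_B>0$ with the following property. Let $u_1$ be $B$-close and $u_2$ be $B$-regular on $[t_0,t_1]\subset(0,T_B]$. Assume that $\PP(u_1)=0$ and $\PP(u_2)=\RR$, with $\|\RR\|\le B\kappa^2/t$. Then $N=N(u_1,u_2)$ satisfies, for $t\in[t_0,t_1]$,
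\begin{gather}
\|\bs u_1(t)-\bs u_2(t)\|_\HH\le C_BN(t)/\kappa(t),\label{eq:NH}\\
N(t)\le C_B\Big(\frac t{t_0}\Big)^{\nu/2}N(t_0)+C_B\int_{t_0}^t\Big(\frac ts\Big)^{\nu/2}\|\RR(s)\|\ud s .\label{eq:diff}
\end{gather}
\end{proposition}

\begin{proof}
Constants may depend on $B$, and $o(1)$ denotes a quantity that tends to zero with $T_B$, uniformly in $u_1,u_2$. We work in $r\le t$ and put
\begin{gather*}
\ell_j=\ell[u_j],\quad\Gamma_j=\Gamma_{\ell_j},\quad g_j=u_j-Q_{\ell_j},\quad Y_j=Y[u_j]=(\Phi_j,\Psi_j),\\
\mu=\ell_1-\ell_2,\quad h=g_1-g_2,\quad Y=Y_1-Y_2=(\Phi,\Psi),\quad[Y]=[Y]_{\ell_1}.
\end{gather*}
Note that $Y$ vanishes for $r\ge t$, and that $\kappa|\mu|/\lam=|\mu|/t\le N$.

\emph{Step 1: fixed time estimates.} By \eqref{eq:mod} with $\rho=\lam\kappa^{-1/4}$ and \eqref{eq:reg}, we have $|g_2|\lesssim\kappa^{3/2}$ for $r\le\rho$. Elsewhere $|g_2|\lesssim\eps$. Hence
\begin{equation}\label{eq:g2}
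|g_2|_\lam\lesssim\kappa^{3/2}+\eps\kappa^{1/8}=o(\kappa).
\end{equation}
We subtract, for $j=1,2$, the identities
\[
\Psi_j=\p_rg_j-\frac{\sin(Q_{\ell_j}+g_j)-\sin Q_{\ell_j}}r,\qquad\int_0^t\big(G(Q_{\ell_j}+g_j)-G(Q_{\ell_j})\big)\ud r=0 .
\]
Since $|Q_{\ell_1}-Q_{\ell_2}|\lesssim\lam^{-1}|\mu|\Lambda Q_\lam$ and $\|r^{-1}\Lambda Q_\lam g_2\|\lesssim|g_2|_\lam$, we get
\[
\|\Psi-A_{\ell_1}h\|+\frac1\lam\Big|\int G'(Q_{\ell_1})h\ud r\Big|\lesssim\eps\|h\|_H+\frac{|\mu|}\lam|g_2|_\lam .
\]
By \eqref{eq:T} and \eqref{eq:g2}, $\|h-\TT_{\ell_1}\Psi\|_H\lesssim\eps\|h\|_H+o(N)$. Therefore
\begin{equation}\label{eq:h}
\|h\|_H\lesssim N,\qquad|h|_\lam\lesssim[Y]+o(N).
\end{equation}
Together with \eqref{eq:Gamma} this gives
\begin{equation}\label{eq:w}
\|\bs u_1-\bs u_2\|_\HH\lesssim\frac{|\mu|}\lam+N,\qquad|u_1-u_2|\lesssim\frac{|\mu|}{r+\lam}+N,
\end{equation}
and \eqref{eq:NH} follows.

\emph{Step 2: the scales.} By \eqref{eq:mod},
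\[
\ell_j'=\lam'+\int G'(u_j)\Phi_j\ud r-\lam'\int\big(G'(Q_{\ell_j}+g_j)-G'(Q_{\ell_j})\big)\Gamma_j\ud r .
\]
In particular $|\ell_2'|\lesssim\kappa$. Subtracting and using \eqref{eq:reg}, \eqref{eq:h} and \eqref{eq:w},
\begin{equation}\label{eq:mu}
|\mu'|\lesssim[Y]+\eps\|Y\|+\kappa^2\|u_1-u_2\|_{L^\infty}+\kappa\Big(\|h\|_{L^\infty}+\eps\frac{|\mu|}\lam\Big)\lesssim[Y]+o(N).
\end{equation}

\emph{Step 3: the equation for $Y$.} Since $A_{\ell_j}\Gamma_j=0$,
\[
\Big(\p_r-\frac{\cos u_j}r\Big)\Gamma_j=E_j:=2\,\frac{\cos Q_{\ell_j}-\cos(Q_{\ell_j}+g_j)}{r^2+\ell_j^2}.
\]
By \eqref{eq:sys}, $\p_tY=\A_{u_1}Y+S$, where $S=S_1+S_2+S_3-(\RR,0)$ and
\begin{gather*}
S_1=\big(\p_t(\lam'\chi_t(\Gamma_1-\Gamma_2)),\,-\lam'(\p_r\chi_t)(\Gamma_1-\Gamma_2)\big),\\
S_2=\big(0,-\lam'\chi_t(E_1-E_2)\big),\qquad S_3=\frac{\cos u_1-\cos u_2}r\,Y_2^\perp .
\end{gather*}
By \eqref{eq:Gamma}, $\|\Gamma_1-\Gamma_2\|\lesssim|\mu|/\lam$ and $\|\p_t(\Gamma_1-\Gamma_2)\|\lesssim|\mu'|/\lam+|\ell_2'||\mu|/\lam^2$. Also $|E_1-E_2|\lesssim(|h|+|\mu||g_2|/\lam)/(r^2+\lam^2)$. Hence
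\[
t\|S_1\|+t\|S_2\|\lesssim\frac{|\mu|}t+|\mu'|+|h|_\lam+\frac{|\mu|}\lam|g_2|_\lam\lesssim\frac{|\mu|}t+[Y]+o(N).
\]
For $\lam\le r\le t$ we have $|u_j-\pi|\lesssim\lam/r+\eps$. So \eqref{eq:w} gives
\[
\ang{r/\lam}^2\frac{|\cos u_1-\cos u_2|}r\lesssim\frac r{\lam^2}\Big(\frac{|\mu|}r+N\Big)\Big(\frac\lam r+\eps\Big)\lesssim\frac{|\mu|+t\eps N}{\lam^2},
\]
and \eqref{eq:reg} yields $t\|S_3\|_{L^2(r\ge\lam)}\lesssim|\mu|/t+\eps N$.

Now let $J=[s,s']\subset[t_0,t_1]$ with $s'\le2s$. Put $e_J=\int_J\|\RR\|$ and $M_J=\sup_JN+e_J$. By Lemma~\ref{l:pot} with $\rho\simeq\lam(s)$, \eqref{eq:reg} and \eqref{eq:w},
\[
\int_J\|S_3\|_{L^2(r\le\lam)}\lesssim\kappa(s)^2\Big(\frac s{\lam(s)}\sup_J\Big(\frac{|\mu|}\lam+N\Big)+e_J\Big)\lesssim\frac1s\sup_J|\mu|+o(M_J).
\]
Altogether,
\begin{equation}\label{eq:S}
\int_J\|S\|\lesssim\frac1s\sup_J|\mu|+\frac1s\int_J[Y]+e_J+o(M_J)\lesssim M_J .
\end{equation}

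\emph{Step 4: conclusion.} By \eqref{eq:rage} with $\varrho=1$ and \eqref{eq:S}, we have $s^{-1}\int_J[Y]\lesssim(\delta+C_\delta\kappa(s))M_J$ for any fixed $\delta>0$, once $T_B$ is small. Thus $s^{-1}\int_J[Y]=o(M_J)$. Now \eqref{eq:mu}, \eqref{eq:enid} and \eqref{eq:S} give, with a constant $C_1\ge1$,
\[
\sup_J\frac{|\mu|}s\le\frac{|\mu(s)|}s+o(M_J),\qquad\sup_J\|Y\|\le\|Y(s)\|+C_1\frac{|\mu(s)|}s+C_1e_J+o(M_J).
\]
In particular $M_J\lesssim N(s)+e_J$. Let $\tilde N=\|Y\|+2C_1|\mu|/t\simeq N$. If $s'=2s$, the two inequalities show that
\[
\tilde N(2s)\le\tilde N(s)+C_1e_J+o(M_J)\le2^{\nu/2}\tilde N(s)+Ce_J
\]
for small $T_B$. Iterating over $s=2^kt_0$ proves \eqref{eq:diff}.
\end{proof}

\section{Construction of a regular blow-up solution}\label{s:constr}

In this section $\sigma<0$, so that $F>0$.

\subsection{The equation for the scale}
Define
\[
\K\alpha(t)=\int_0^t\frac{\alpha(t-s)-\alpha(t)}s\ud s=\int_0^1\frac{\alpha(t-tx)-\alpha(t)}x\ud x .
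\]

\begin{lemma}\label{l:lam}
For small $t$ there is a function $\alpha\simeq F/L$, with $|D^k\alpha|\lesssim\alpha$ for $k\le3$, such that $\lam(t):=\int_0^t(t-s)\alpha(s)\ud s$ satisfies
\begin{equation}\label{eq:ide}
\alpha\Big(\log\frac{2t}\lam-\frac12\Big)+\K\alpha-\frac{(\lam')^2}{2\lam}=F+e,\qquad|e|\lesssim\eps^{6/5}\alpha .
\end{equation}
Moreover, \eqref{eq:rate}, \eqref{eq:law} and \eqref{eq:kappa} hold.
\end{lemma}

\begin{proof}
Let $\alpha_0=F/L$, so that $|D^k\alpha_0|\le C_k\alpha_0$ and $\int_0^t\alpha_0\simeq t\alpha_0$. We use the norm $\|\alpha\|_*=\max_{k\le3}\sup_{t\le T}|D^k\alpha|/\alpha_0$. The operator $\K$ is unbounded in this norm. We therefore apply the midpoint rule on $0\le x\le\beta:=\eps(t)^{2/5}$, and set
\[
\tilde\K\alpha(t)=\int_\beta^1\frac{\alpha(t-tx)-\alpha(t)}x\ud x+2\big(\alpha(t-t\beta/2)-\alpha(t)\big).
\]
The error of the midpoint rule is $|\K\alpha-\tilde\K\alpha|\lesssim\beta^3\alpha_0\|\alpha\|_*$. Since $|D^k\beta|\lesssim\beta$, we have $D^k\tilde\K\alpha=\tilde\K D^k\alpha+O(\alpha_0\|\alpha\|_*)$ for $k\le3$. Also $\int_\beta^1\alpha_0(t-tx)\ud x/x\le(\frac25L+C)\alpha_0(t)$. Hence, for $k\le3$,
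\[
|D^k\tilde\K\alpha|\le(\tfrac45L+C)\alpha_0\|\alpha\|_*,\qquad|D^k\tilde\K\alpha_0|\lesssim\alpha_0,
\]
where the second bound uses the fourth derivative of $\alpha_0$. Equation \eqref{eq:ide}, with $\tilde\K$ in place of $\K$ and $e=0$, reads
\[
\alpha=\alpha_0-\frac1L\Big(\tilde\K\alpha+\alpha\Big(\log\frac{2t\eps}\lam-\frac12\Big)-\frac{(\lam')^2}{2\lam}\Big).
\]
On the ball $\|\alpha-\alpha_0\|_*\le1/2$ we have $\lam\simeq t\lam'\simeq t^2\alpha_0$ and $\log(2t\eps/\lam)=\log L+O(1)$. So, as $T\to0$, the right side has Lipschitz constant at most $4/5+o(1)$ on this ball, and it moves $\alpha_0$ by $o(1)$. Its fixed point satisfies \eqref{eq:ide} and \eqref{eq:kappa}.

Since $|\K\alpha|+(\lam')^2/\lam\lesssim\alpha$, we obtain
\begin{equation}\label{eq:Falpha}
F=\alpha\log(t/\lam)+O(\alpha).
\end{equation}
We integrate twice and use $|\log(s/\lam(s))-\log(t/\lam(t))|\lesssim\log(t/s)$. This gives \eqref{eq:law}. Then \eqref{eq:rate} follows from \eqref{eq:kar} and $\log(t/\lam)=(1+o(1))L$.
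\end{proof}

\subsection{The approximate solution}
Let $y=r/\lam$, and note that $\alpha=\lam''\simeq\kappa/t$. The wave emitted by the bubble is
\[
v_0(t,r)=-\frac2r\int_r^t\alpha(t-s)\sqrt{s^2-r^2}\ud s\quad(r<t),\qquad v_0=0\quad(r\ge t).
\]
It solves $\Box v_0=0$ in $r>0$, because $r^{-1}(t^2-r^2)^{1/2}\mathbf 1_{t>r}$ does. Its regular part $v=v_0+2\lam/r$ solves $\Box v=2\alpha/r$.

\begin{lemma}\label{l:v}
We have $\|\bs v_0(t)\|_{\HH(r\ge t/4)}\lesssim\kappa$. For $r\le t/4$,
\begin{gather*}
v=r\Big(\alpha\log\frac{2t}r+\frac\alpha2+\K\alpha\Big)+O\Big(\alpha\frac{r^3}{t^2}\log\frac tr\Big),\\
\p_rv+\frac vr=2\alpha\log\frac tr+O(\alpha),\qquad|\p_tv|\lesssim\alpha .
\end{gather*}
\end{lemma}

\begin{proof}
For $t/4\le r<t$, differentiation under the integral gives
\[
\frac{|v_0|}t+|\nabla_{t,r}v_0|\lesssim t^{-1/2}\int_0^{t-r}\frac{\alpha(s)\ud s}{\sqrt{t-r-s}}\lesssim\frac{\kappa(t-r)}{\sqrt{t(t-r)}} .
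\]
The first claim follows from $\int_0^t\kappa(s)^2\ud s/s\lesssim\kappa(t)^2$.

Let $r\le t/4$ and $j(x)=x-\sqrt{(x^2-1)_+}>0$. Then $v=2\int_0^t\alpha(t-s)j(s/r)\ud s$. The function $j_1=j-1/(2x)$ is $O(x^{-1}\ang x^{-2})$, and explicit integration gives, for $R\ge2$,
\[
\int_0^Rj\ud x=\frac14+\frac12\log2R+O(R^{-2}),\qquad\int_0^Rxj_1\ud x=O(R^{-1}).
\]
We write
\[
v=2r\alpha\int_0^{t/r}j\ud x+r\K\alpha+2\int_0^t\big(\alpha(t-s)-\alpha(t)\big)j_1(s/r)\ud s .
\]
For $s\le t/2$ we insert $\alpha(t-s)-\alpha(t)=-s\alpha'+O(\alpha s^2/t^2)$. For $s\ge t/2$ we use $|j_1(s/r)|\lesssim r^3/t^3$ and $\int_0^t\alpha\lesssim t\alpha$. This proves the expansion of $v$.

The next claim follows by the same splitting from
\[
\p_rv+\frac vr=2\int_r^t\frac{\alpha(t-s)\ud s}{\sqrt{s^2-r^2}} .
\]
Finally $(t\p_t+r\p_r)v=2\int_0^t(\alpha+D\alpha)(t-s)j(s/r)\ud s=O(v)$, which bounds $\p_tv$.
\end{proof}

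The inner correction is $z=\lam\alpha Z(y)$, where
\begin{equation}\label{eq:Z}
\LL_1Z=Z_0:=\frac{8y(1-\log y)}{(1+y^2)^2}-\frac2{y(1+y^2)} .
\end{equation}
We take the solution
\[
Z(y)=-\Lambda Q(y)\int_1^y\frac1{x\Lambda Q(x)^2}\int_0^xZ_0\Lambda Q\,x'\ud x'\ud x .
\]
Since $\int_0^\infty Z_0\Lambda Q\,y\ud y=4-2-2=0$, the inner integral is $O(x^2)$ at zero and $O(x^{-2}\log x)$ at infinity. So for $k\le2$,
\begin{equation}\label{eq:Zb}
|(y\p_y)^kZ|\lesssim y(1+|\log y|)\quad(y\le1),\qquad|(y\p_y)^kZ|\lesssim\frac{1+\log^2y}y\quad(y\ge1).
\end{equation}
We define
\[
u_a=\pi+u^*+v_0+\chi_t\Big(Q_\lam-\pi+\frac{2\lam}r+z\Big).
\]

\begin{proposition}\label{p:app}
There is $B_0$ such that, for small $t$, the map $u_a$ is $B_0$-regular, $\|\PP(u_a)\|\le B_0\kappa^2/t$, and $\ell[u_a]=\lam(1+O(\kappa^2))$.
\end{proposition}

\begin{proof}
Clearly \eqref{eq:ext} holds, and $\PP(u_a)=0$ for $r>t$.

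\emph{The region $t/4\le r\le t$.} Let $w$ be the last term in the definition of $u_a$. Here $|\nabla_{t,r}^kw|\lesssim\kappa^3L^2t^{-k}$ for $k\le2$, and $|u^*|+|v_0|\lesssim\eps$. Since $\Box v_0=0$ and $\PP(u^*)=0$, we get $\PP(u_a)=\Box w+O(\eps^3/t^2)=O(\eps^3/t^2)$. The $L^2$ norm of this term is $O(\eps^3/t)$. In this region the norms of $\bs u_a-\bs Q_\lam$ and $Y[u_a]$ are $O(\eps)$, while $\ang y^{-2}\lesssim\kappa^2$.

\emph{The region $r\le t/4$.} Here $u_a=Q_\lam+h$, where $h=W+z$ and $W=u^*+v$. By Lemmas~\ref{l:rad} and \ref{l:v} and by \eqref{eq:ide},
\begin{equation}\label{eq:W}
W=r\Big(\frac{(\lam')^2}{2\lam}+\alpha(1-\log y)\Big)+re+W_1,\qquad|W_1|\lesssim\eps(r/t)^{5/2}.
\end{equation}
By \eqref{eq:Falpha}, $F=\alpha(\log y+\log(t/r)+O(1))$, and so $Fr/t\lesssim\alpha(1+|\log y|)$. The same two lemmas and \eqref{eq:Zb} then give
\begin{equation}\label{eq:hb}
|h|/r+|\p_rh|+|\p_th|\lesssim\alpha(1+|\log y|).
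\end{equation}
It follows that $\|\bs u_a-\bs Q_\lam\|_{\HH(r\le t)}\lesssim\eps$ and $\ell[u_a]=\lam(1+O(\kappa^2))$. Moreover,
\[
Y[u_a]=\big(\p_th+\lam'(\Gamma_{\ell[u_a]}-\Gamma_\lam),\ O(|\p_rh|+|h|/r)\big).
\]
Thus the left side of \eqref{eq:reg} is $O(\alpha\lam+\kappa^3+\eps\kappa^2)=O(\kappa^2)$. The pointwise bounds above also show that $\bs u_a$ is continuous in $\HH_1$ and lies locally in $\mathcal S$.

To compute the error, we note that
\[
\p_t^2Q_\lam=-\alpha\Gamma_\lam+\frac{4r\lam(\lam')^2}{(r^2+\lam^2)^2},\qquad
\p_t^2+\LL_\lam=\Box-\frac{8\lam^2}{(r^2+\lam^2)^2},
\]
and that $\Box W=2\alpha/r+r^{-2}(u^*-f(u^*))$. After inserting \eqref{eq:W}, the terms containing $(\lam')^2$ cancel each other. The terms containing $\alpha$ cancel $\LL_\lam z$, by \eqref{eq:Z}. What remains is
\[
\PP(u_a)=\p_t^2z-\frac{8\lam^2(re+W_1)}{(r^2+\lam^2)^2}+\frac{u^*-f(u^*)}{r^2}+\frac{f(Q_\lam+h)-f(Q_\lam)-f'(Q_\lam)h}{r^2}.
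\]
By \eqref{eq:Zb}, the first term has norm $O(\kappa^3L^{5/2}/t)$. The second has norm $O(|e|+\eps\kappa^{3/2}/t)$, and $|e|\lesssim\eps^{6/5}\kappa/t$. The last two are bounded by $Cr^{-2}(|u^*|^3+|h|^3+\Lambda Q_\lam h^2)$, which has norm $O(\eps^3/t)$ by \eqref{eq:hb}. Since $\eps\simeq L\kappa$, each of these is $O(\kappa^2/t)$.
\end{proof}

\subsection{The exact solution}

\begin{proposition}\label{p:exist}
There are $B_1,T>0$ and a $B_1$-regular solution $\bs u_c$ of \eqref{eq:wm} on $(0,T]$ with $\ell[u_c]=\lam(1+O(\kappa))$. It is a one-bubble solution with radiation $\bs u_0^*$.
\end{proposition}

\begin{proof}
Let $t_n\downarrow0$, and let $u_n$ solve \eqref{eq:wm} with $\bs u_n(t_n)=\bs u_a(t_n)$. Finite speed of propagation gives \eqref{eq:ext} for $t\ge t_n$. As long as $u_n$ is $2B_0$-close and $t\le T$, Propositions~\ref{p:diff} and \ref{p:app} give
\begin{equation}\label{eq:un}
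N(u_n,u_a)\lesssim\kappa^2,\qquad\|\bs u_n-\bs u_a\|_\HH+|\ell[u_n]/\lam-1|\lesssim\kappa=o(\eps).
\end{equation}
For small $T$, independent of $n$, this strictly improves the closeness assumption. It also prevents concentration of energy at a positive time. So \eqref{eq:un} holds on $[t_n,T]$, and $u_n$ is $B_1$-regular there with $B_1$ independent of $n$.

Decrease $T$ so that $T\le T_{B_1}$. For $n'>n$ we have $N(u_n,u_{n'})(t_n)\lesssim\kappa(t_n)^2$ by \eqref{eq:un}. Hence
\[
N(u_n,u_{n'})(t)\lesssim(t/t_n)^{\nu/2}\kappa(t_n)^2\longrightarrow0\qquad(n\to\infty).
\]
By \eqref{eq:NH}, $\bs u_n$ converges in $\HH_1$, locally uniformly on $(0,T]$. The limit $\bs u_c$ is a solution and inherits the bounds. They imply $\|\bs u_c-\bs Q_\lam-\bs u^*\|_\HH\lesssim\eps$, and hence \eqref{eq:one}.
\end{proof}

\section{Classification and uniqueness}\label{s:class}

Let $\bs u_0^*$ be admissible, with $\sigma$ of either sign, and let $\bs u$ satisfy \eqref{eq:one}. Lemma~\ref{l:mod} applies for small $t$, and $\ell=\ell[u]$ satisfies $\ell/\bar\lam\to1$.

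Put $X^*=(\phi^*,\psi^*)=X[\pi+u^*]$. Since $\E(\bs u)=\E(\bs Q)+\E(\bs u^*)$, the Bogomol'nyi identity gives $\|X[u]\|=\|X^*\|$. By \eqref{eq:ext}, the two norms over $r\le t$ are also equal. So \eqref{eq:rad} and Lemma~\ref{l:mod} yield
\begin{equation}\label{eq:apriori}
\|X[u]\|_{L^2(r\le t)}+\|\bs u-\bs Q_\ell\|_{\HH(r\le t)}+|\ell'|+\ell/t\lesssim\eps .
\end{equation}
To apply Proposition~\ref{p:diff} it remains to compare $\ell$ with $\lam$.

\subsection{Energy estimate for the error}
Define
\begin{gather*}
m(t)=\sup_{s\le t}\frac{\ell(s)}s,\qquad d=\sqrt{\eps m},\qquad\bs g=(g,\dot g)=\bs u-\bs Q_\ell-\bs u^*,\\
\omega=1-\chi_\ell,\qquad Y=(\dot g,\Psi)=X[u]-(\phi^*,\omega\psi^*),\qquad P=|\ell'|+|g\mathbf 1_{r\le t}|_\ell .
\end{gather*}
The function $d$ is nondecreasing, $m\lesssim d\lesssim\eps$ and $\ell|F|\le d^2$. The pair $Y$ vanishes for $r\ge t$, and $\|Y\|+\|\bs g\|_\HH\lesssim\eps$.

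\begin{lemma}\label{l:energy}
We have $\p_tY=\A_uY+S$ with $\|S\|\lesssim|F|$, and
\begin{equation}\label{eq:Yd}
\|Y\|+\|\bs g\|_\HH+P\lesssim d,\qquad P\lesssim[Y]_\ell+\eps d .
\end{equation}
Moreover, there is a function $\tilde\ell=\ell(1+O(\eps))$ such that
\begin{equation}\label{eq:Yid}
\|Y(t)\|^2=8F\tilde\ell-8\int_0^tF'\tilde\ell\ud s+O(\eps d^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $n=\|Y\|+d$. We have
\[
\Psi=\chi_\ell\psi^*+\p_rg-\frac{\sin(Q_\ell+u^*+g)-\sin Q_\ell+\sin u^*}r .
\]
At $g=0$ the numerator equals $(1+\cos Q_\ell)\sin u^*+\sin Q_\ell(\cos u^*-1)$. Since $|u^*|\lesssim r|F|$, it follows that
\[
\|\Psi-A_\ell g\|_{L^2(r\le t)}+\frac1\ell\Big|\int G'(Q_\ell)g\ud r\Big|\lesssim\eps\|g\|_H+\ell|F|,
\]
where the second term is estimated from the definition of $\ell$. Also $\|g\|_{H(r\ge t)}\lesssim\ell/t\lesssim d$, and $\ell'=\int G'(Q_\ell)\dot g\ud r+O(\eps n)$ by \eqref{eq:mod}. Thus \eqref{eq:T} gives
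\begin{equation}\label{eq:gn}
\|\bs g\|_\HH\lesssim n,\qquad P\lesssim[Y]_\ell+\eps n .
\end{equation}

Put $c=\cos u+\cos u^*$. By \eqref{eq:sys}, applied to $u$ and to $\pi+u^*$,
\[
S=\Big(\big(\p_r\omega+\tfrac cr\omega\big)\psi^*-\chi_\ell\p_t\phi^*,\ \ -\tfrac cr\phi^*+\chi_\ell\p_t\psi^*-(\p_t\omega)\psi^*\Big).
\]
Let $k(y)=-y\chi'(y)+(1+\cos Q)(1-\chi)$. This function vanishes near $0$, it satisfies $|k|+|yk'|\lesssim\ang y^{-2}$, and
\[
\int_0^\infty k\Lambda Q\ud y=\int_0^\infty\big(y\Lambda Q\,(1-\chi)\big)'\ud y=2 .
\]
We claim that
\begin{equation}\label{eq:Smain}
\big\|S+\big(2Fr^{-1}k(r/\ell),0\big)\big\|_{L^2(r\le t)}\lesssim|F|n .
\end{equation}
For $t/2\le r\le t$ this follows from $|c|+|k(r/\ell)|\lesssim n$ and $\|X^*\|_{L^2(r\le t)}\lesssim t|F|$. For $r\le t/2$, \eqref{eq:rad} gives
\[
|\phi^*|+|\psi^*+2F|\lesssim|F|r/t,\qquad|\p_tX^*|\lesssim|F|/t .
\]
With $a=u^*+g$ we have
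\[
c-(1+\cos Q_\ell)=(1+\cos Q_\ell)(\cos a-1)+(\cos u^*-\cos a)-\sin Q_\ell\sin a .
\]
This is $O((\Lambda Q_\ell+|g|)(|g|+|u^*|))$, so its norm in $L^2((0,t),\mathrm dr/r)$ is at most a constant times $\|g\|_H+\ell|F|\log^{1/2}(t/\ell)\lesssim n$. We may therefore replace $c$ by $1+\cos Q_\ell$. The terms containing $\phi^*$, $\psi^*+2F$ or $\p_tX^*$ then have norm $O(|F|\ell/t)$, and $\|(\p_t\omega)\psi^*\|\lesssim|F||\ell'|$. This proves \eqref{eq:Smain}, and hence $\|S\|\lesssim|F|$.

Let $\tilde\ell=\ell-\frac12\int_0^\infty k(r/\ell)g\ud r=\ell(1+O(\eps))$. Since $\p_tg=\dot g+\ell'\Gamma_\ell$, we have $\tilde\ell'=-\frac12\int k(r/\ell)\dot g\ud r+O(n^2)$. By \eqref{eq:enid} and \eqref{eq:Smain},
\[
\frac{\mathrm d}{\mathrm dt}\|Y\|^2=8F\tilde\ell'+O(|F|n^2).
\]
We integrate from $0$ and then by parts. Since $|F|\ell+\int_0^t|F'|\ell\lesssim d^2$, we obtain $\sup_{s\le t}\|Y\|^2\lesssim d^2+\eps\sup_{s\le t}\|Y\|^2$. So $n\lesssim d$, and both \eqref{eq:Yd} and \eqref{eq:Yid} follow.
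\end{proof}

\subsection{The sign of the radiation}

\begin{proposition}\label{p:sign}
We have $\sigma<0$.
\end{proposition}

\begin{proof}
Otherwise $F<0$. Since $\ell/t\to0$, there are arbitrarily small $t$ with $\ell(t)=tm(t)$. We use $|F|'=(\nu-1+o(1))|F|/s$, $\ell(s)\le sm(t)$ and \eqref{eq:kar} in \eqref{eq:Yid}. At these times we obtain
\[
\|Y(t)\|^2\le8d^2\Big(-1+\frac{(\nu-1)_+}\nu+o(1)\Big)<0,
\]
which is impossible.
\end{proof}

\subsection{The blow-up rate}
From now on $F>0$. By Lemma~\ref{l:energy} and \eqref{eq:rage} with $\varrho=1$, for every $\delta>0$ and small $t$ we have $\int_{t/2}^t|\ell'|\lesssim(\delta+C_\delta\eps)t\eps$. Summing over dyadic intervals gives
\begin{equation}\label{eq:small}
m=o(\eps),\qquad d=o(\eps).
\end{equation}
For a $C^1$ radius $R(t)$ with $8\ell\le R\le t$ and $|R'|\le1$, define
\[
\zeta=4\ell\log\frac R\ell-\ang{g,\chi_R\Gamma_\ell},\qquad b=-\ang{\dot g,\chi_R\Gamma_\ell}.
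\]

\begin{lemma}\label{l:zb}
With constants independent of $R$,
\begin{gather*}
\Big|\zeta-4\ell\log\frac R\ell\Big|\lesssim Rd,\qquad|b|\lesssim d\log^{1/2}\frac R\ell,\qquad|\zeta'-b|\lesssim d+\frac\ell R,\\
|b'-4F|\lesssim F\Big(\eps+\frac\ell R\Big)+\frac dR+\frac{d\,P}\ell .
\end{gather*}
\end{lemma}

\begin{proof}
The first two bounds follow from \eqref{eq:Gamma} and \eqref{eq:Yd}. For the third, use also $\p_tg=\dot g+\ell'\Gamma_\ell$ and $\|\p_t(\chi_R\Gamma_\ell)\|_{L^1(r\ud r)}\lesssim1$. Next, the equations for $u$ and $u^*$ give
\[
b'=\ang{g,\LL_\ell(\chi_R\Gamma_\ell)}-\ang{\dot g,\p_t(\chi_R\Gamma_\ell)}+\int\mathcal N\chi_R\Gamma_\ell\frac{\mathrm dr}r,
\]
where $\mathcal N=f(Q_\ell+u^*+g)-f(Q_\ell)-f(u^*)-f'(Q_\ell)g$. The function $\LL_\ell(\chi_R\Gamma_\ell)$ is $O(R^{-3})$ and is supported in $r\simeq R$. So the first term is $O(d/R)$. The second is $O(d/R+d|\ell'|/\ell)$. Finally,
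\[
\mathcal N=-(\Lambda Q_\ell)^2\sin2u^*+O\big(\Lambda Q_\ell|u^*|^2+|g||u^*|(\Lambda Q_\ell+|u^*|)+g^2\big).
\]
Since $r^{-1}\sin2u^*=-2F+O(Fr/t)$ and $\int(\Lambda Q)^3\ud y=2$, the main term contributes $4F+O(F\ell/R)$. The three error terms contribute $O(F^2\ell\log(t/\ell))$, $O(Fd)$ and $O(P^2/\ell)$. The first two of these are $O(F\eps)$, and $P\lesssim d$.
\end{proof}

The term $d\,P/\ell$ can be controlled only when $\ell/t$ is comparable to its past maximum. We show that this is always the case, using convexity on a short time scale.

\begin{lemma}\label{l:mono}
We have $\ell(t)/t=(1+o(1))m(t)$.
\end{lemma}

\begin{proof}
Given $t_1$, choose $t_0\le t_1$ such that $\ell_0:=\ell(t_0)=t_0m(t_1)$. Fix a large constant $K$, and put
\[
\tau=K\sqrt{\ell_0/F(t_0)},\qquad J=[t_0-\tau,\min(t_1,t_0+\tau)].
\]
Below $o(1)$ refers to $t_1\to0$ with $K$ fixed, and implicit constants do not depend on $K$. By \eqref{eq:small}, $\tau=o(t_0)$ and $\ell_0=o(\tau)$. On $J$ we have
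\begin{equation}\label{eq:line}
\ell(t)\le t\ell_0/t_0,\qquad d\lesssim\sqrt{F(t_0)\ell_0}=K\ell_0/\tau,\qquad F=(1+o(1))F(t_0).
\end{equation}
By \eqref{eq:rage} with $\varrho=1$ and Lemma~\ref{l:energy}, for every $\delta>0$,
\[
\int_JP\lesssim(\delta+o(1))K\ell_0+C_\delta\ell_0\big(\tau F(t_0)+\sup_Jd\big).
\]
Hence $\int_JP=o(\ell_0)$, and so $\ell=(1+o(1))\ell_0$ on $J$. If $t_1\in J$, this is the claim.

Suppose instead that $t_1>t_0+\tau$. We apply Lemma~\ref{l:zb} on $J$ with $R=\tau$, and write $\Delta_\tau\zeta=\zeta(t_0+\tau)+\zeta(t_0-\tau)-2\zeta(t_0)$. Since $\tau\int_Jd\,P/\ell\lesssim K\int_JP=o(\ell_0)$,
\[
\Delta_\tau\zeta=\int_J(\tau-|t-t_0|)\,b'\ud t+O(K\ell_0)=\big(4K^2+O(K)+o(1)\big)\ell_0 .
\]
On the other hand, $\zeta=4\ell\log(\tau/\ell_0)+O(K\ell_0)$ on $J$. For large $K$ and small $t_1$ it follows that $\Delta_\tau\ell>0$. But the first inequality in \eqref{eq:line} gives $\Delta_\tau\ell\le0$, a contradiction.
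\end{proof}

\begin{proposition}\label{p:rate}
We have $\ell(t)/\lam(t)\to1$ as $t\to0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:mono}, $d^2\simeq F\ell$. The weight $\varrho=(F/\ell)^{1/2}\simeq d/\ell$ satisfies $\ell|\varrho'|/\varrho\to0$, $\varrho d\simeq F$ and $\varrho\ell\simeq d$. We apply \eqref{eq:rage} on $[t_0,t]$ and let $t_0\to0$. For every $\delta>0$ and small $t$ this gives
\[
\int_0^t\frac{d\,P}\ell\ud s\lesssim\delta\eps+C_\delta\eps^2 ,
\]
so the integral is $o(\eps)$. Now use Lemma~\ref{l:zb} with $R=t$. As $t\to0$ we have $\zeta\to0$ and $b^2\lesssim\eps(\ell/t)\log(t/\ell)\to0$. Integrating twice and using \eqref{eq:small}, we find $b=4\int_0^tF+o(\eps)$, and then
\[
\ell\log\frac t\ell=\int_0^t(t-s)F(s)\ud s+o(t\eps).
\]
By \eqref{eq:kar} this implies $\log(t/\ell)=(1+o(1))L$. Comparison with \eqref{eq:law} finishes the proof.
\end{proof}

\subsection{Proof of the main results}

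\begin{proof}[Proof of Theorem~\ref{t:main}]
Propositions~\ref{p:sign} and \ref{p:rate} give part (b). Lemma~\ref{l:lam} and Proposition~\ref{p:exist} give all of part (a) except \eqref{eq:err}. That bound follows from \eqref{eq:Yd} applied to $u_c$, since $d\simeq\eps L^{-1/2}$ and $\|Q_{\ell[u_c]}-Q_\lam\|_H\lesssim\kappa$.

For part (c), let $\bs u$ satisfy \eqref{eq:one}. By \eqref{eq:apriori} and Propositions~\ref{p:exist} and \ref{p:rate}, there are $B$ and $T\le T_B$ such that $u$ is $B$-close and $u_c$ is $B$-regular on $(0,T]$. By \eqref{eq:apriori} and \eqref{eq:Gamma}, $N(u,u_c)\lesssim\eps$. For $0<t_0<t\le T$, Proposition~\ref{p:diff} therefore gives
\[
N(u,u_c)(t)\lesssim(t/t_0)^{\nu/2}\eps(t_0)\le(t_0/t)^{\nu/4}\eps(t).
\]
Letting $t_0\to0$ and using \eqref{eq:NH}, we get $\bs u=\bs u_c$ on $(0,T]$. Uniqueness for the Cauchy problem extends this to the common interval of existence.
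\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:cont}]
Let $\iota=-\operatorname{sgn}\sigma$, and let $\bs u_c$ be the solution from Theorem~\ref{t:main} with radiation $\iota\bs u_0^*$. Then $\iota(\bs u_c-\bs\pi)$ has the required properties.

Conversely, a solution $\bs u$ with these properties cannot extend to $t=0$, because its energy exceeds $\E(\bs u_0^*)$. So \eqref{eq:sr} holds, and the energy forces $n=1$. Then $\bs\pi+\iota_1\bs u$ is a one-bubble solution with radiation $\iota_1\bs u_0^*$. Part (b) gives $\iota_1=\iota$, and part (c) gives $\bs u=\iota(\bs u_c-\bs\pi)$.
\end{proof}

\end{document}
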